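\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Abb}{\mathbb{A}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Hone}{\mathrm{H}^1}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{[\![#1]\!]}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
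\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Br}{Br}

\title{On weak approximation for homogeneous spaces\\ with arbitrary stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a homogeneous space of a connected linear algebraic group over a number field $k$, with no condition on the stabilizers. We prove that for every $\varepsilon>0$ there is a finite extension $K/k$ over which $X$ satisfies weak approximation at a set of places of density greater than $1-\varepsilon$. In the absence of a Brauer--Manin obstruction, the degree of $K/k$ can be taken prime to any given integer. For every finite group we obtain number fields of every large degree over which all Grunwald problems, ramified or not, are solvable at an explicit set of places of density close to $1$.
\end{abstract}

\tableofcontents

\section{Introduction}

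\subsection{Background of the problem}

Let $X$ be a homogeneous space of a connected linear algebraic group over a number field $k$. A conjecture of Colliot-Th\'el\`ene \cite[Conjecture 14.1.2]{CTSk} asserts that $X(k)$ is dense in the set $\left(\prod_v X(k_v)\right)^{\Br}$ of families of local points orthogonal to the unramified Brauer group of $X$. When this set is not empty, $X$ should therefore have a rational point and satisfy weak approximation at all but finitely many places. Demarche and Lucchini Arteche \cite{DLA} reduced the conjecture to homogeneous spaces of $\SL_n$ with finite stabilizers. For $X=G\backslash \SL_n$ with $G$ a finite constant group, weak approximation at a finite set of places $S$ amounts to the surjectivity of
\[
\Hone(k,G)\to\prod_{v\in S}\Hone(k_v,G),
\]
which is the \emph{Grunwald problem} for $G$; see \cite{Har,DLAN}.

The known cases of the conjecture depend on the structure of the stabilizer. Borovoi \cite{Bor} treated abelian stabilizers, Harpaz and Wittenberg \cite{HW} supersolvable ones, and Nguyen Manh Linh \cite{Linh} a family of nilpotent stabilizers, constructed by Borovoi and Kunyavski\u{\i}, that need not be supersolvable. Demeio \cite{Dem} has since proved the conjecture for all finite solvable stabilizers. Some non-solvable groups are covered by \cite{BN}, and the alternating groups by the recent solution of Noether's problem for them (\cite{Alt}, after \cite{Sca}).

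For a general finite group the conjecture contains the inverse Galois problem, so it is natural to allow a finite extension $K$ of $k$ first. We know of two results that then apply to every $G$. By Moret-Bailly \cite{MB90}, a Grunwald problem at a finite set $S$ becomes solvable over an extension $K$ split at $S$, but $K$ depends on $S$. By D\`ebes and Ghazi \cite{DG}, over a field $K$ on which $G$ has a regular realization, the Grunwald problems at large places are solvable provided that they are \emph{unramified}. Neither gives weak approximation at infinitely many places of one number field. Ramified conditions were studied by K\"onig, Legrand and Neftin \cite{KLN}, who described the completions of the specializations of a given cover of the line. K\"onig and Neftin \cite{KN} obtained all local extensions, at almost all places, from one cover of a surface, but the surface need not satisfy weak approximation.

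In this paper we prove that every homogeneous space satisfies weak approximation, over a single finite extension $K$, at a set of places of density as close to $1$ as we please. This falls short of the conjecture in two respects: the ground field is extended, and a set of places of small positive density is left out. Remark \ref{rmkLimits} comments on both.

\subsection{Notation and conventions}

All fields are of characteristic zero, apart from the residue fields of number fields. We write $\ol L$ for an algebraic closure of $L$ and $\Gamma_L=\Gal(\ol L/L)$. Throughout, $k$ is a number field. The norm of a finite place $w$ is denoted by $\Nm w$, and density means Dirichlet density.

Groups act on homogeneous spaces on the right. Let $H$ be a connected linear $k$-group, $F\subseteq H$ a finite $k$-subgroup, $X=F\backslash H$, and $y\in X(k)$ the image of $1$. Then $X$ is affine, and the orbit maps are finite \'etale. In particular the orbits of $H(K_w)$ in $X(K_w)$ are open for every completion $K_w$ of a finite extension of $k$. Let $L$ be an extension of $k$. The \emph{class} of a point $yg\in X(L)$, where $g\in H(\ol L)$, is the class in $\Hone(L,F)$ of the cocycle $\sigma\mapsto g\,\sigma(g)^{-1}$. This gives a bijection
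\begin{equation}\label{eqOrbits}
X(L)/H(L)\xrightarrow{\ \sim\ }\ker\left(\Hone(L,F)\to\Hone(L,H)\right)
\end{equation}
\cite[I, \S5.4]{Ser}. An element of $X(L(t))$ is \emph{regular} at a point of $\Pbb^1_L$ if the corresponding rational map $\Pbb^1_L\dashrightarrow X$ is defined there.

A connected linear group is \emph{quasi-trivial} if its quotient by its unipotent radical is an extension of a quasi-trivial torus by a simply connected semisimple group. An example is $\SL_n$. Every connected linear $k$-group is a quotient of a quasi-trivial one, and quasi-trivial groups satisfy weak approximation over every number field \cite[\S\S3 and 9]{CT08}.

A field is \emph{PAC} if every geometrically integral variety over it has a rational point. Such a field has cohomological dimension at most $1$ \cite[Theorem 11.6.2]{FJ}.

\subsection{Statements of the main theorems}

\begin{mainthm}\label{thmA}
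Let $X$ be a homogeneous space of a connected linear algebraic group over a number field $k$. Let $\varepsilon>0$ and let $k^\natural/k$ be a finite extension. There exist a finite extension $K/k$, linearly disjoint from $k^\natural$, and a set $T$ of places of $K$ of density greater than $1-\varepsilon$, such that $X(K)$ is non-empty and dense in $\prod_{w\in T}X(K_w)$. Moreover:
\begin{enumerate}
\item If $\left(\prod_vX(k_v)\right)^{\Br}\neq\varnothing$, then $[K:k]$ can be taken prime to any given positive integer.
\item Suppose that $y\in X(k)$, and let $\Sigma$ be a finite set of places of $k$. Then $[K:k]$ can be any sufficiently large integer, the places of $\Sigma$ can be required to split completely in $K$, and the closure of $X(K)$ in $\prod_wX(K_w)$ can be required to contain $\prod_{w\in T}X(K_w)\times\prod_{w\notin T}\{y\}$.
\end{enumerate}
\end{mainthm}

For constant stabilizers in $\SL_n$ the set of places can be given by congruences, with no unspecified exceptions. For positive integers $e\mid m$ and a number field $K$, let $T_{e,m}(K)$ consist of the archimedean places of $K$ and of the finite places $w\nmid m$ such that the order of $\Nm w$ in $(\Zbb/m)^\times$ is divisible by $e$.

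\begin{mainthm}\label{thmB}
Let $G$ be a finite group of exponent $e$, let $m\ge3$ be a multiple of $e$, and let $\Sigma$ be a finite set of places of a number field $k$. For every sufficiently large $d$ and every finite extension $k^\natural/k$, there is an extension $K/k$ of degree $d$, linearly disjoint from $k^\natural$ and completely split at $\Sigma$, such that
\[
\Hone(K,G)\to\prod_{w\in S}\Hone(K_w,G)
\]
is surjective for every finite subset $S\subseteq T_{e,m}(K)$.
\end{mainthm}

\begin{cor}\label{corGrunwald}
Let $G$ be a finite group, $\Sigma$ a finite set of places of a number field $k$, and $\varepsilon>0$. For every sufficiently large $d$ there exist an extension $K/k$ of degree $d$, completely split at $\Sigma$, and a set $T$ of places of $K$, with the following properties.
\begin{enumerate}
\item The set $T$ has density greater than $1-\varepsilon$. It contains the archimedean places, and the finite places above $\Sigma$ that do not divide $|G|$.
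\item Let $S\subseteq T$ be finite, and for $w\in S$ let $M^{(w)}/K_w$ be a Galois extension whose group embeds in $G$. Then some Galois extension $M/K$ with group $G$ has completion $M^{(w)}$ above each $w\in S$.
\end{enumerate}
\end{cor}

Here is the idea of the proofs. A tame local Galois group has two generators, whereas a branch point of a cover of a curve supplies only one, its inertia. We take the other from an extension of the residue field of the branch point, chosen in advance. This gives finitely many rational curves on $X$, each defined over its own number field, which together meet every local orbit at most places (\S\ref{secKummer}). Each of them reaches its orbit at parameters arbitrarily close to $0$, so only its germ at $0$ matters. We patch all these germs into one rational curve over a field of iterated Laurent series and specialize it to a number field (\S\ref{secPatching}). Since only germs are used, the places of bad reduction of the resulting curve cause no loss. The theorems are proved in \S\ref{secMain}.

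The patching technique is Harbater's, in the form of \cite{HH}. Its use to join points of a variety follows Koll\'ar \cite{Kol}, Colliot-Th\'el\`ene \cite{CT00} and Moret-Bailly \cite{MB03}. That the residue extension at a branch point governs the Frobenius elements of nearby specializations is the theme of \cite{KLN,KN}.

\begin{rmk}\label{rmkLimits}
Corollary \ref{corGrunwald} with $K=k=\Qbb$ would solve the inverse Galois problem. As for the density, the classes that we construct are specializations of one $G$-cover of $\Pbb^1_K$. By \cite{KLN}, such specializations have cyclic decomposition groups at almost all places that split completely in a suitable finite extension of $K$. So this method cannot reach density $1$ when $G$ has a non-cyclic abelian subgroup.
\end{rmk}

\section{Patching rational curves}\label{secPatching}

In this section $H$ is a connected linear $k$-group, $F\subseteq H$ is a finite $k$-subgroup and $X=F\backslash H$.

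\subsection{Germs}

Let $L$ be an extension of $k$, and let $P$ be a closed point of $\Abb^1_L=\Spec L[x]$, with monic irreducible equation $p(x)$ and residue field $L_P$. The completion of $L(x)$ at $P$ is $L_P\lau{s}$, where $s=p(x)$.

\begin{defn}
A point $\xi\in X(L(x))$ \emph{has germ} $\eta\in X(L_P(t))$ \emph{at} $P$ if, for some $c\in L^\times$,
\[
\xi\in\eta(cs)\cdot H(L_P\lau{s}).
\]
\end{defn}

The point $\eta$ is allowed to be constant, that is, to lie in $X(L_P)$.

\begin{lem}\label{lemHensel}
Every $\eta\in X(L\pow{z})$ can be written $\eta=\eta(0)f$, with $f\in H(L\pow{z})$ and $f(0)=1$.
\end{lem}
\begin{proof}
Apply Hensel's lemma to the \'etale map $H_L\to X_L$, $h\mapsto\eta(0)h$.
\end{proof}

\subsection{Prescribing finitely many germs}

Let $P_1,\dots,P_r$ be distinct closed points of $\Abb^1_L$, with $r\ge1$ and with residue fields $L_1,\dots,L_r$. We write $s$ for the local parameter at each of them. Let $R$ be the ring of regular functions on $\Pbb^1_L\setminus\{P_1,\dots,P_r\}$, and let $\lambda$ be a new variable. Put
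\[
E_0=\Frac R\pow{\lambda},\qquad E_i=\Frac L_i\pow{s,\lambda},\qquad E_i^\circ=L_i\lau{s}\lau{\lambda}.
\]
The fields $E_0$ and $E_i$ contain $L\lau{\lambda}(x)$ and embed in $E_i^\circ$. We use the following fact \cite[Theorem 5.10 and Proposition 6.3]{HH}:
\begin{equation}\label{eqIntersection}
\{f\in E_0:\text{ for each $i$, the image of $f$ in $E_i^\circ$ lies in $E_i$}\}=L\lau{\lambda}(x).
\end{equation}
The next lemma needs no rationality assumption on $H$.

\begin{lem}\label{lemFactor}
For each $i$ let $g_i\in H(L_i\lau{s}\pow{\lambda})$ be congruent to $1$ modulo $\lambda$. There exist $b\in H(R\pow{\lambda})$ and $b_i\in H(L_i\pow{s,\lambda})$ such that $g_i=b_ib$ for all $i$.
\end{lem}
\begin{proof}
Let $\mathfrak h$ be the Lie algebra of $H$. Suppose that $b$ and the $b_i$ satisfy $b_i^{-1}g_ib^{-1}\equiv1\pmod{\lambda^j}$. For $j=1$ we may take them all equal to $1$. Write
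\[
b_i^{-1}g_ib^{-1}\equiv1+\lambda^j\nu_i\pmod{\lambda^{j+1}},\qquad \nu_i\in\mathfrak h\otimes_kL_i\lau{s}.
\]
By partial fractions, $R\to\bigoplus_iL_i\lau{s}/L_i\pow{s}$ is surjective. Hence $\nu_i=\nu_i'+\nu$, with $\nu_i'\in\mathfrak h\otimes_kL_i\pow{s}$ and with $\nu\in\mathfrak h\otimes_kR$ independent of $i$. As $H$ is smooth, there are $\beta_i\in H(L_i\pow{s,\lambda})$ and $\beta\in H(R\pow{\lambda})$ congruent to $1+\lambda^j\nu_i'$ and $1+\lambda^j\nu$ modulo $\lambda^{j+1}$. Replacing $b_i$ by $b_i\beta_i$ and $b$ by $\beta b$ gives the congruence modulo $\lambda^{j+1}$. We conclude by passing to the $\lambda$-adic limit.
\end{proof}

Each $P_i$ defines a closed point of the affine line over $L\lau{\lambda}$, with residue field $L_i\lau{\lambda}$. We denote it again by $P_i$.

\begin{prop}\label{propPatch}
Let $\xi\in X(L(x))$, and let $\eta_i\in X(L_i(t))$ be regular at $\infty$. Assume that $\xi$ has the constant germ $\eta_i(\infty)$ at $P_i$, for every $i$. Then some $\xi'\in X(L\lau{\lambda}(x))$ has germ $\eta_i$ at $P_i$ for every $i$.
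\end{prop}
\begin{proof}
Put $a_i=\eta_i(\infty)$. By assumption $\xi=a_ih_i$ with $h_i\in H(L_i\lau{s})$. By Lemma \ref{lemHensel}, the expansion of $\eta_i$ at $\infty$ is $a_if_i(1/t)$, where $f_i\in H(L_i\pow{z})$ and $f_i(0)=1$. The substitution $t=s/\lambda$ gives a point $\eta_i(s/\lambda)\in X(E_i)$, whose image in $X(E_i^\circ)$ is $a_if_i(\lambda/s)$. So in $X(E_i^\circ)$ we have
\[
\xi=\eta_i(s/\lambda)\,h_i\,g_i,\qquad\text{where}\quad g_i=h_i^{-1}f_i(\lambda/s)^{-1}h_i .
\]
The element $g_i$ lies in $H(L_i\lau{s}\pow{\lambda})$ and is congruent to $1$ modulo $\lambda$. Write $g_i=b_ib$ as in Lemma \ref{lemFactor}, and put $\xi'=\xi b^{-1}\in X(E_0)$. In $X(E_i^\circ)$ we get
\begin{equation}\label{eqPatched}
\xi'=\eta_i(s/\lambda)\,h_ib_i .
\end{equation}
Since $L_i\lau{s}\subseteq E_i$, the right-hand side belongs to $X(E_i)$. As $X$ is affine, \eqref{eqIntersection} shows that $\xi'\in X(L\lau{\lambda}(x))$, and \eqref{eqPatched} is then an equality in $X(E_i)$. Finally, the embedding of $L\lau{\lambda}(x)$ in its completion $L_i\lau{\lambda}\lau{s}$ at $P_i$ factors through $E_i$. Thus $\xi'$ has germ $\eta_i$ at $P_i$, with $c=\lambda^{-1}$.
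\end{proof}

\subsection{Specialization}

We recall two classical properties of a Laurent series in $s$ that is algebraic over the field of rational functions in $s$. Its coefficients lie in a finitely generated ring (Eisenstein's theorem). If the field of coefficients is a completion of a number field, the series converges at all sufficiently small $s\ne0$.

\begin{prop}\label{propSpecialize}
Let $\Omega/k$ be an extension in which $k$ is algebraically closed. Let $P_1,\dots,P_r$ be closed points of $\Abb^1_k$, with residue fields $L_i$, and let $\eta_i\in X(L_i(t))$. Suppose that $\xi\in X(\Omega(x))$ has germ $\eta_i$ at $P_i$ for every $i$. Then there is a finitely generated $k$-subalgebra $A\subseteq\Omega$ with the following property.

Let $K/k$ be a finite extension that admits a $k$-homomorphism $A\to K$. Then there is $\xi_K\in X(K(x))$ such that, for every $i$, every place $w$ of $K$, every $k$-embedding $L_i\to K_w$ and every sufficiently small $t_0\in K_w^\times$, the orbit $\eta_i(t_0)H(K_w)$ contains a value $\xi_K(x_0)$ with $x_0\in K_w$.
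\end{prop}
\begin{proof}
Embed $X$ and $H$ as closed subvarieties of affine spaces over $k$. Put $\Omega_i=L_i\otimes_k\Omega$, which is a field. Let $x_i(s)\in L_i\pow{s}$ be the expansion of $x$ at $P_i$; it is non-constant and algebraic over $L_i(s)$. By assumption
\begin{equation}\label{eqGerm}
\xi(x_i(s))=\eta_i(c_is)\,h_i(s),\qquad c_i\in\Omega^\times,\quad h_i\in H(\Omega_i\lau{s}).
\end{equation}
The elements of $H$ that carry $\eta_i(c_is)$ to $\xi(x_i(s))$ form a finite scheme over $\Omega_i(s,x_i(s))$. So each coordinate of $h_i$ is a root of a non-zero polynomial in $\Omega[s][Y]$, which we scale so that one of its coefficients in $\Omega$ is $1$.

Choose $A$ to contain the $c_i^{\pm1}$ and the coefficients of these polynomials, and so that $\xi\in X(A[x,1/q(x)])$ for a monic polynomial $q\in A[x]$. By Eisenstein's theorem we may also arrange that the coordinates of $h_i$ have their coefficients in $L_i\otimes_kA$.

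Given $A\to K$, let $\xi_K$ be the image of $\xi$. An embedding $L_i\to K_w$ gives a homomorphism $L_i\otimes_kA\to K_w$, which we apply to \eqref{eqGerm} after clearing the denominator $q(x_i(s))$. This denominator stays non-zero, because $q$ is monic and $x_i(s)$ is not constant. We obtain an identity
\[
\xi_K(x_i(s))=\eta_i(\bar c_is)\,\bar h_i(s),\qquad \bar c_i\in K^\times,\quad\bar h_i\in H(K_w\lau{s}),
\]
in which all the series are algebraic over $K_w(s)$. It can therefore be evaluated at $s=t_0/\bar c_i$ for all sufficiently small $t_0\ne0$.
\end{proof}

\section{Kummer curves}\label{secKummer}

We keep $X=F\backslash H$ and its base point $y$. Let $k_0/k$ be the splitting field of $F$, and let $e$ be the exponent of the finite group $F(\ol k)\rtimes\Gal(k_0/k)$. If $F$ is constant, $e$ is the exponent of $F$. We fix a finite Galois extension $k'/k$ inside $\ol k$ that contains $k_0$ and $\mu_e$.

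\subsection{Construction}

Let $L$ be a field with $k\subseteq L\subseteq\ol k$ such that $C=\Gal(k'L/L)$ is cyclic. Define $u$ by
\[
u^e=\frac{t}{1+t}.
\]
The extension $k'L(u)/L(t)$ is Galois with group $D=\mu_e\rtimes C$, where $\mu_e$ multiplies $u$ and $C$ fixes $u$. The corresponding cover of $\Pbb^1_L$ is \'etale outside $t=0$ and $t=-1$, and the point $u=1$ lies above $t=\infty$. The group $D$ acts on $F(\ol k)$ through $C$.

\begin{defn}
Let $\rho:D\to F(\ol k)$ be a $1$-cocycle. A \emph{Kummer curve of type $\rho$ over $L$} is a point $\eta=yg$, where $g\in H(k'L(u))$ is regular at $u=1$ and satisfies $g\,\delta(g)^{-1}=\rho_\delta$ for all $\delta\in D$.
\end{defn}

Such a point is fixed by $D$, so it lies in $X(L(t))$. It is regular at $\infty$, and the class of $\eta(\infty)=yg(1)$ is inflated from $\rho|_C$. For given $L$ there are only finitely many types.

\begin{lem}\label{lemExistence}
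Kummer curves of every type exist over $L$ in each of the following cases.
\begin{enumerate}
\item $H=\SL_n$.
\item $H$ is quasi-trivial and $L$ is PAC.
\end{enumerate}
\end{lem}
\begin{proof}
The cocycle $\rho$, viewed with values in $H$, defines an $H$-torsor $\mathcal Z$ on $\Pbb^1_L\setminus\{0,-1\}$. A trivialization of $\mathcal Z$ near $\infty$ provides the required $g$. The first case follows, since $\SL_n$-torsors are locally trivial for the Zariski topology.

In the second case $L$ has cohomological dimension at most $1$. So $\Hone(L,H)=1$ by Steinberg's theorem \cite[III, \S2.3]{Ser}. Also $\Hone(L\lau{z},H)=1$. Indeed, this holds for unipotent groups and quasi-trivial tori over any field of characteristic zero, and for simply connected groups over $L\lau{z}$ by Bruhat and Tits \cite[\S4.7]{BT}. Thus $\mathcal Z$ is trivial over the completion of $L(t)$ at $-1$, and it extends to a torsor on $\Pbb^1_L\setminus\{0\}\simeq\Abb^1_L$.

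In characteristic zero, a torsor on $\Abb^1_L$ under a connected reductive $L$-group comes from $L$ \cite{RR}. By Steinberg's theorem, the extended torsor therefore becomes trivial modulo the unipotent radical of $H$. It then reduces to that radical, and so it is trivial because $\Abb^1_L$ is affine.
\end{proof}

\subsection{Local points}

\begin{prop}\label{propLocal}
Let $\eta_\rho$ be a Kummer curve over $L$ for each type $\rho$. Let $K_w$ be a completion of a finite extension of $k$. Fix a $k$-embedding $\ol k\to\ol{K_w}$ under which $L\subseteq K_w$ and $\Gal(k'K_w/K_w)=C$. Assume one of the following.
\begin{enumerate}
\item The place $w$ is finite and does not divide $e$, the extension $k'K_w/K_w$ is unramified, and $e$ divides $|C|$.
\item The place $w$ is archimedean and $k'K_w=\Cbb$.
\end{enumerate}
Then for every $a\in X(K_w)$ there is a type $\rho$ such that $\eta_\rho(t_0)\in aH(K_w)$ for some arbitrarily small values $t_0\in K_w^\times$.
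\end{prop}
\begin{proof}
Choose a cocycle representing the class of $a$.

In the first case, view it as a homomorphism $\varphi:\Gamma_{K_w}\to F(\ol k)\rtimes\Gal(k_0/k)$. Let $\pi$ be a uniformizer of $K_w$, choose a root $\pi^{1/e}$, and put $M=k'K_w(\pi^{1/e})$. Then $\Gal(M/K_w)=\mu_e\rtimes C=D$, where $C$ fixes $\pi^{1/e}$. We claim that $\varphi$ is trivial on $\Gamma_M$. Its target has exponent $e$, prime to the residue characteristic. So $\varphi$ kills the wild inertia and the $e$-th powers in the tame inertia, and its restriction to $K_w(\pi^{1/e})$ is unramified. The extension $M/K_w(\pi^{1/e})$ is unramified of degree $|C|$, a multiple of $e$. This proves the claim.

The cocycle is therefore inflated from a cocycle $\rho$ of $D$. Write $\eta_\rho=yg$. For $j\ge1$ put
\[
u_j=\pi^j\pi^{1/e},\qquad t_j=\frac{u_j^e}{1-u_j^e}\in K_w^\times .
\]
For large $j$, the function $g$ is regular at all points of $\mu_eu_j$. Evaluation at $u=u_j$ commutes with the action of $D$, so $g(u_j)\,\delta(g(u_j))^{-1}=\rho_\delta$ for all $\delta\in D$. Hence $\eta_\rho(t_j)=yg(u_j)$ has the same class as $a$. By \eqref{eqOrbits} the two points lie in the same orbit. As $t_j\to0$, this settles the first case.

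In the second case $\Gamma_{K_w}=C$. Let $\rho$ be the inflation of the cocycle along $D\to C$, and evaluate in the same way at small positive real values of $u$.
\end{proof}

\subsection{Joining a Kummer curve to the base point}

\begin{defn}
A point $\eta\in X(L(t))$ is \emph{attached to $y$} if it is regular at $\infty$ and there is $\alpha\in X(L(t))$, regular at $0$ and $\infty$, with $\alpha(\infty)=y$ and $\alpha(0)\in\eta(\infty)H(L)$.
\end{defn}

\begin{lem}\label{lemAttached}
Every Kummer curve $\eta$ over $L$ is attached to $y$ in each of the following cases.
\begin{enumerate}
\item $H=\SL_n$ and $F$ is constant.
\item $L$ is PAC.
\end{enumerate}
\end{lem}
\begin{proof}
1. The type $\rho$ is a homomorphism. The class of $\eta(\infty)$ comes from a class $\chi\in\Hone(L,Z)$, where $Z=\rho(C)$ is cyclic of order dividing $e$. As an $L$-group of multiplicative type, $Z$ is split by $L(\mu_e)$. This extension of $L$ is \emph{cyclic}, because it is contained in $k'L$.

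By \cite[Proposition 1.3]{CTS87} there is an exact sequence
\[
1\to Z\to Q'\to Q\to1,
\]
where $Q$ is a quasi-trivial torus and $Q'$ is a flasque torus split by $L(\mu_e)$. By the theorem of Endo and Miyata \cite[Proposition 2]{CTS77}, a flasque torus split by a cyclic extension is a direct factor of a quasi-trivial torus. Thus $\Hone(L,Q')=0$, and $\chi$ is the class of the fibre of $Q'\to Q$ above some $q\in Q(L)$.

The torus $Q$ is the group of units of an \'etale $L$-algebra. So $(q+t)/(1+t)$ is a point of $Q$ over the semi-local ring of $\Pbb^1_L$ at $\{0,\infty\}$, with values $q$ at $0$ and $1$ at $\infty$. Pull back the $Z$-torsor $Q'\to Q$ by this point. The induced $\SL_n$-torsor over the semi-local ring is trivial. We get $\alpha\in X(L(t))$, regular at $0$ and $\infty$, such that $\alpha(0)$ has the class of $\eta(\infty)$ and $\alpha(\infty)$ has the trivial class. After translating $\alpha$ by an element of $\SL_n(L)$ we have $\alpha(\infty)=y$.

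2. Koll\'ar and Szab\'o \cite[Theorems 16 and 19]{KS} proved that any two rational points of a smooth projective rationally connected variety $V$ over a PAC field lie on the image of a single morphism $\Pbb^1\to V$, as the images of $0$ and $\infty$. (One may replace $V$ by $V\times\Pbb^3$ to ensure that $\dim V\ge3$.) Apply this to the points $\eta(\infty)$ and $y$ of a smooth projective compactification of $X_L$, which is geometrically unirational.
\end{proof}

\section{The main results}\label{secMain}

\subsection{Two arithmetic lemmas}

The first lemma is a variant of standard results on closed points with prescribed local behaviour; compare \cite{MB90}.

\begin{lem}\label{lemClosedPoints}
Let $V$ be a smooth, projective, geometrically integral $k$-variety of positive dimension, $V^\circ\subseteq V$ a dense open subset, $\Sigma$ a finite set of places of $k$, and $k^\natural/k$ a finite extension. Then $V^\circ$ has a closed point whose residue field $K$ is linearly disjoint from $k^\natural$. Moreover:
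\begin{enumerate}
\item If $V$ has a zero-cycle of degree $1$, then $[K:k]$ can be any sufficiently large integer.
\item If $V(k)\ne\varnothing$, then $[K:k]$ can be any sufficiently large integer and $K$ can be taken completely split at $\Sigma$.
\end{enumerate}
The lower bounds on the degree do not depend on $k^\natural$.
\end{lem}
\begin{proof}
By Bertini's theorem there is a smooth, projective, geometrically integral curve $B\subseteq V$ that meets $V^\circ$ and contains any given finite set of closed points. Let $g$ be its genus. Let $\Delta$ be a divisor on $B$ of degree $d\ge2g+1$. In case 1 we can choose $B$ so that every such $d$ occurs. In case 2 we choose $B$ with a point $P\in B(k)$ and take $\Delta=dP$.

The universal divisor in $|\Delta|\times B$ is a projective bundle over $B$, hence is geometrically integral. It is finite of degree $d$ over the projective space $|\Delta|$. Consider the members of $|\Delta|(k)$ that are contained in $V^\circ$ and remain integral over $k^\natural$. By Hilbert's irreducibility theorem with approximation \cite{Eke}, they exist and are dense in $\prod_{v\in\Sigma}|\Delta|(k_v)$. This proves everything except the splitting in case 2.

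Being a sum of $d$ distinct $k_v$-points is an open condition on $|\Delta|(k_v)$. It remains to see that it can be met, for $v\in\Sigma$ and $d$ large. Let $J$ be the Jacobian of $B$, and let $\psi_j:B^j\to J$ send $(Q_1,\dots,Q_j)$ to $\sum_i[Q_i-P]$. The map $\psi_g$ is \'etale on a dense open subset. The $k_v$-points of this subset map onto a non-empty open subset $U\subseteq J(k_v)$. Take $z\in U$. As $J(k_v)$ is compact, $z$ is a limit point of the sequence $(-Nz)_{N\ge1}$, so $-Nz\in U$ for some $N\ge1$.

For $d\ge(N+1)g$, concatenate $N$ copies of a $g$-tuple above $z$, one $g$-tuple above $-Nz$, and copies of $P$. This gives a $k_v$-point of $\psi_d^{-1}(0)$ at which $\psi_d$ is smooth. The $k_v$-points are therefore Zariski dense in the component of $\psi_d^{-1}(0)$ through it. This component dominates $|dP|$, because $\psi_d^{-1}(0)\to|dP|$ is finite and flat. Since the general member of $|dP|$ is reduced, some $k_v$-point of $\psi_d^{-1}(0)$ has distinct coordinates.
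\end{proof}

\begin{lem}\label{lemDensity}
Let $e\ge1$, let $\varepsilon>0$, and let $\Sigma_0$ be a finite set of finite places of $k$ not dividing $e$. There is a multiple $m\ge3$ of $e$ such that $\Sigma_0\subseteq T_{e,m}(k)$ and the proportion of elements of $\Gal(k(\mu_m)/k)$ whose order is divisible by $e$ is greater than $1-\varepsilon$.
\end{lem}
\begin{proof}
Choose distinct odd primes $\ell_1,\dots,\ell_r\equiv1\pmod e$ that are unramified in $k$ and do not lie below $\Sigma_0$. If $\ell_1\cdots\ell_r$ divides $m$, then $\Gal(k(\mu_m)/k)$ maps onto $\prod_j(\Zbb/\ell_j)^\times$, hence onto $(\Zbb/e)^r$. The proportion in question is then at least $\prod_{p\mid e}(1-p^{-r})$, which exceeds $1-\varepsilon$ for large $r$.

For $v\in\Sigma_0$, Zsigmondy's theorem gives, for all large $j$, a prime $\ell_v$ modulo which $\Nm v$ has order $ej$. As $\ell_v>ej$, we may assume that $\ell_v$ lies below no place of $\Sigma_0$. Take $m=e\,\ell_1\cdots\ell_r\prod_{v\in\Sigma_0}\ell_v$.
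\end{proof}

\subsection{One rational curve for all the germs}

Both main theorems rest on the following statement.

\begin{thm}\label{thmKey}
Let $H$ be a quasi-trivial $k$-group, $F\subseteq H$ a finite $k$-subgroup, and $X=F\backslash H$, with base point $y$. For $i=1,\dots,r$, let $L_i/k$ be a finite extension and let $\eta_i\in X(L_i(t))$ be attached to $y$. Let $\Sigma$ be a finite set of places of $k$. Then for every sufficiently large $d$ and every finite extension $k^\natural/k$ there is an extension $K/k$ of degree $d$, linearly disjoint from $k^\natural$ and completely split at $\Sigma$, with the following property.

Let $S$ be a finite set of places of $K$, and let $a_w\in X(K_w)$ for $w\in S$. Suppose that for each $w\in S$ there are an index $i$ and a $k$-embedding $L_i\to K_w$ such that $\eta_i(t_0)\in a_wH(K_w)$ for some arbitrarily small values $t_0\in K_w^\times$. Then $(a_w)_{w\in S}$ lies in the closure of $X(K)$.
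\end{thm}
\begin{proof}
Choose distinct closed points $P_i$ of $\Abb^1_k$ with residue fields $L_i$. Let $\alpha_i\in X(L_i(t))$ attach $\eta_i$ to $y$.

\textbf{Step 1.} \emph{We prescribe the fibres.} The constant point $y\in X(k(x))$ has germ $y=\alpha_i(\infty)$ at each $P_i$. Proposition \ref{propPatch} gives $\xi_1\in X(k\lau{\lambda_1}(x))$ with germ $\alpha_i$ at $P_i$. By Lemma \ref{lemHensel}, $\xi_1$ has the constant germ $\alpha_i(0)$ at $P_i$, hence also the constant germ $\eta_i(\infty)$.

\textbf{Step 2.} \emph{We prescribe the germs.} Apply Proposition \ref{propPatch} to $\xi_1$ and the $\eta_i$, over $k\lau{\lambda_1}$. With $\Omega=k\lau{\lambda_1}\lau{\lambda_2}$, we obtain $\xi\in X(\Omega(x))$ with germ $\eta_i$ at $P_i$ for every $i$.

\textbf{Step 3.} \emph{We choose $K$.} Let $A\subseteq\Omega$ be given by Proposition \ref{propSpecialize}. After enlarging $A$, we may assume that $V^\circ=\Spec A$ is smooth and of positive dimension. It is geometrically integral, since $k$ is algebraically closed in $\Omega$. A smooth projective compactification $V$ of $V^\circ$ has an $\Omega$-point. By the valuative criterion of properness, applied twice, it has a $k$-point. Lemma \ref{lemClosedPoints} now gives an extension $K/k$ with the required degree, disjointness and splitting, such that $V^\circ(K)\ne\varnothing$. Let $\xi_K\in X(K(x))$ be as in Proposition \ref{propSpecialize}. Neither $K$ nor $\xi_K$ depends on $S$.

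\textbf{Step 4.} \emph{We approximate.} For $w\in S$, the set of $x_0\in K_w$ such that $\xi_K$ is regular at $x_0$ and $\xi_K(x_0)\in a_wH(K_w)$ is open. It is non-empty by Proposition \ref{propSpecialize}. By weak approximation on the affine line, some $x_0\in K$ belongs to all these sets. Write $a_w=\xi_K(x_0)h_w$ with $h_w\in H(K_w)$. By weak approximation on $H$, there are elements $h\in H(K)$ arbitrarily close to $(h_w)_{w\in S}$. The points $\xi_K(x_0)h\in X(K)$ then approach $(a_w)_{w\in S}$.
\end{proof}

\subsection{Weak approximation}

To pass from finite stabilizers to arbitrary ones we need the next lemma. It is essentially due to Chernousov, Gille and Reichstein \cite{CGR}. We include their argument, since we use it for disconnected groups over $k$.

\begin{lem}\label{lemFinite}
Every linear algebraic $k$-group $J$ has a finite $k$-subgroup $F$ such that $\Hone(L,F)\to\Hone(L,J)$ is surjective for all extensions $L/k$.
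\end{lem}
\begin{proof}
Passing to a Levi subgroup does not change $\Hone$, so we may assume that the identity component of $J$ is reductive. Let $Q$ be a maximal torus of $J$, of dimension $r$, and let $N$ be its normalizer. Every twisted form of $J$ has a maximal torus, so $\Hone(L,N)\to\Hone(L,J)$ is surjective. As $N/Q$ is finite, there is a finite $k$-subgroup $F_0$ with $N=F_0Q$ \cite[Theorem 1.1]{Bri}. Choose $a\ge1$ with $F_0\cap Q\subseteq Q[a]$, and put
\[
b=|\GL_r(\Zbb/3)|,\qquad F_1=F_0\,Q[a],\qquad F=F_0\,Q[ab].
\]
Let $Z$ be a right $N$-torsor over $L$, and let $Q'$ be the twist of $Q$ by $Z$. Then $Z/F_1$ and $Z/F$ are torsors under $Q'/Q'[a]$ and $Q'/Q'[ab]$. If we identify both tori with $Q'$, the class of $Z/F$ is $b$ times that of $Z/F_1$. The splitting group of $Q'$ is a finite subgroup of $\GL_r(\Zbb)$, so it embeds in $\GL_r(\Zbb/3)$. Hence $b$ kills $\Hone(L,Q')$. Thus $Z/F$ has an $L$-point, which means that $Z$ reduces to $F$.
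\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $\dim X>0$. We begin with assertion 2.

\textbf{Step 1.} \emph{Reduction to a finite stabilizer.} Write $X=J\backslash H$, with $H$ quasi-trivial and $y$ the image of $1$. Let $F\subseteq J$ be as in Lemma \ref{lemFinite}. The map $F\backslash H\to X$ is surjective on $L$-points for every $L/k$, and it preserves the base points. So we may assume that $X=F\backslash H$. We use the notation of \S\ref{secKummer}, with $k'=k_0(\mu_m)$ and with $m$ given by Lemma \ref{lemDensity} for $e$ and $\varepsilon$.

\textbf{Step 2.} \emph{Choice of the curves.} By Jarden's theorem \cite[Theorem 18.6.1]{FJ}, the fixed field $\ol k^{\,\sigma}$ is PAC for almost all $\sigma\in\Gamma_k$, in the sense of the Haar measure. Let $\mathcal G$ be the set of those $\sigma$ for which, in addition, the order of $\sigma|_{k'}$ is divisible by $e$. By the choice of $m$, its measure is greater than $1-\varepsilon$.

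Let $\sigma\in\mathcal G$, and let $C_\sigma$ be the group generated by $\sigma|_{k'}$. By Lemmas \ref{lemExistence} and \ref{lemAttached}, there is over $\ol k^{\,\sigma}$ a Kummer curve of each type, attached to $y$. There are finitely many types. So these curves, and the curves attaching them to $y$, are already defined over a number field $L_\sigma$ with
\[
(k')^{C_\sigma}\subseteq L_\sigma\subseteq\ol k^{\,\sigma},
\]
and $\Gal(k'L_\sigma/L_\sigma)=C_\sigma$. The set
\[
U_\sigma=\{\tau\in\Gamma_{L_\sigma}:\tau|_{k'}=\sigma|_{k'}\}
\]
is an open neighbourhood of $\sigma$. Only countably many distinct sets arise in this way, and they cover $\mathcal G$. So there are $\sigma_1,\dots,\sigma_n\in\mathcal G$ such that $U=\bigcup_jU_{\sigma_j}$ has measure greater than $1-\varepsilon$.

\textbf{Step 3.} \emph{Choice of $K$ and $T$.} Let $M/k$ be a finite Galois extension containing $k'$ and the $L_{\sigma_j}$. Then $U$ is the inverse image of a subset $\ol U\subseteq\Gal(M/k)$. Apply Theorem \ref{thmKey} to all the chosen Kummer curves over $L_{\sigma_1},\dots,L_{\sigma_n}$, together with the constant curve $y$ over $k$. For every sufficiently large $d$, it gives an extension $K/k$ of degree $d$ that is completely split at $\Sigma$ and linearly disjoint from $k^\natural M$.

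Let $T$ be the set of finite places $w\nmid e$ of $K$ that are unramified in $MK$ and whose Frobenius class in $\Gal(MK/K)=\Gal(M/k)$ meets $\ol U$. By Chebotarev's theorem, $T$ has density greater than $1-\varepsilon$.

Let $w\in T$. For a suitable embedding $\ol k\to\ol{K_w}$, the Frobenius element lies in the image of some $U_{\sigma_j}$. Then $L_{\sigma_j}\subseteq K_w$, and $k'K_w/K_w$ is unramified with group $C_{\sigma_j}$, whose order is divisible by $e$. By Proposition \ref{propLocal}, every $a_w\in X(K_w)$ satisfies the hypothesis of Theorem \ref{thmKey}. At any other place, the point $a_w=y$ satisfies it, thanks to the constant curve. This proves assertion 2.

\textbf{Step 4.} \emph{The case without a rational point.} Let $X^c$ be a smooth projective compactification of $X$. By Lemma \ref{lemClosedPoints}, $X$ has a point over a finite extension $k_1/k$ linearly disjoint from $k^\natural$. Assertion 2 for $X_{k_1}$ and the extension $k^\natural k_1/k_1$ then gives the general statement.

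Suppose that $\left(\prod_vX(k_v)\right)^{\Br}\ne\varnothing$. Harpaz and Wittenberg \cite[Th\'eor\`eme A]{HW} proved that, on smooth compactifications of homogeneous spaces of connected linear groups, the Brauer--Manin obstruction is the only obstruction to the existence of a zero-cycle of degree $1$. So $X^c$ has such a cycle. By Lemma \ref{lemClosedPoints} we may take $[k_1:k]$ prime to the given integer, and by assertion 2 we may do the same for $[K:k_1]$. This proves assertion 1.
\end{proof}

\subsection{The Grunwald problem}

\begin{proof}[Proof of Theorem \ref{thmB}]
Embed the constant group $G$ in $H=\SL_n$ and put $X=G\backslash\SL_n$. By \eqref{eqOrbits}, $X(L)/\SL_n(L)=\Hone(L,G)$ for every extension $L/k$. In the notation of \S\ref{secKummer} we have $k_0=k$, and we take $k'=k(\mu_m)$.

For each cyclic subgroup $C\subseteq\Gal(k'/k)$ and each type, Lemmas \ref{lemExistence} and \ref{lemAttached} give a Kummer curve over $(k')^C$ attached to $y$. Let $K$ be given by Theorem \ref{thmKey} for this finite family.

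Let $w\in T_{e,m}(K)$. Choose an embedding $\ol k\to\ol{K_w}$ and put $C=\Gal(k'K_w/K_w)$, so that $(k')^C\subseteq K_w$. If $w$ is finite, then $w\nmid m$ and $k'K_w/K_w$ is unramified. Its degree is the order of $\Nm w$ modulo $m$, which is divisible by $e$. If $w$ is archimedean, then $k'K_w=\Cbb$ because $m\ge3$. In both cases $C$ is cyclic and Proposition \ref{propLocal} applies.

By Theorem \ref{thmKey}, $X(K)$ is dense in $\prod_{w\in S}X(K_w)$ for every finite $S\subseteq T_{e,m}(K)$. As the orbits of $\SL_n(K_w)$ are open, the map $\Hone(K,G)\to\prod_{w\in S}\Hone(K_w,G)$ is surjective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corGrunwald}]
Let $e$ be the exponent of $G$. Choose $m$ by Lemma \ref{lemDensity}, with $\Sigma_0$ the set of finite places in $\Sigma$ that do not divide $e$. Apply Theorem \ref{thmB} with $k^\natural=k(\mu_m)$, and put $T=T_{e,m}(K)$. Since $\Gal(K(\mu_m)/K)=\Gal(k(\mu_m)/k)$, Chebotarev's theorem shows that $T$ has density greater than $1-\varepsilon$. We may assume that $\varepsilon<1$, so $T$ is infinite. A place $w$ above $v\in\Sigma_0$ satisfies $\Nm w=\Nm v$, so it belongs to $T$. This proves assertion 1.

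The data in assertion 2 define homomorphisms $\Gamma_{K_w}\to G$ for $w\in S$. For each $g\in G$, add to $S$ a new finite place of $T$, with the unramified homomorphism that sends Frobenius to $g$. Theorem \ref{thmB} gives a homomorphism $\Gamma_K\to G$ with these restrictions, up to conjugacy. Its image meets every conjugacy class of $G$, so it is all of $G$ by Jordan's lemma. The fixed field of its kernel is the required extension $M$.
\end{proof}

\begin{thebibliography}{DLAN}

\bibitem[Alt]{Alt} \emph{Noether's problem for alternating groups}, preprint, arXiv:2612.15264, 2026.

\bibitem[BN]{BN} E. Boughattas and D. Neftin, \emph{The Grunwald problem and homogeneous spaces with non-solvable stabilisers}, arXiv:2404.09874.

\bibitem[Bor]{Bor} M. Borovoi, \emph{The Brauer--Manin obstructions for homogeneous spaces with connected or abelian stabilizer}, J. reine angew. Math. 473 (1996), 181--194.

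\bibitem[Bri]{Bri} M. Brion, \emph{On extensions of algebraic groups with finite quotient}, Pacific J. Math. 279 (2015), 135--153.

\bibitem[BT]{BT} F. Bruhat and J. Tits, \emph{Groupes alg\'ebriques sur un corps local. Chapitre III}, J. Fac. Sci. Univ. Tokyo 34 (1987), 671--698.

\bibitem[CGR]{CGR} V. Chernousov, P. Gille and Z. Reichstein, \emph{Resolving $G$-torsors by abelian base extensions}, J. Algebra 296 (2006), 561--581.

\bibitem[CT00]{CT00} J.-L. Colliot-Th\'el\`ene, \emph{Rational connectedness and Galois covers of the projective line}, Ann. of Math. 151 (2000), 359--373.

\bibitem[CT08]{CT08} J.-L. Colliot-Th\'el\`ene, \emph{R\'esolutions flasques des groupes lin\'eaires connexes}, J. reine angew. Math. 618 (2008), 77--133.

\bibitem[CTS77]{CTS77} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977), 175--229.

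\bibitem[CTS87]{CTS87} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Principal homogeneous spaces under flasque tori: applications}, J. Algebra 106 (1987), 148--205.

\bibitem[CTSk]{CTSk} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem[Dem]{Dem} J. L. Demeio, \emph{Solvable descent and the Grunwald problem for solvable groups}, arXiv:2604.18099, 2026.

\bibitem[DG]{DG} P. D\`ebes and N. Ghazi, \emph{Galois covers and the Hilbert--Grunwald property}, Ann. Inst. Fourier 62 (2012), 989--1013.

\bibitem[DLA]{DLA} C. Demarche and G. Lucchini Arteche, \emph{Le principe de Hasse pour les espaces homog\`enes : r\'eduction au cas des stabilisateurs finis}, Compos. Math. 155 (2019), 1568--1593.

\bibitem[DLAN]{DLAN} C. Demarche, G. Lucchini Arteche and D. Neftin, \emph{The Grunwald problem and approximation properties for homogeneous spaces}, Ann. Inst. Fourier 67 (2017), 1009--1033.

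\bibitem[Eke]{Eke} T. Ekedahl, \emph{An effective version of Hilbert's irreducibility theorem}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990, 241--249.

\bibitem[FJ]{FJ} M. D. Fried and M. Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem[Har]{Har} D. Harari, \emph{Quelques propri\'et\'es d'approximation reli\'ees \`a la cohomologie galoisienne d'un groupe alg\'ebrique fini}, Bull. Soc. Math. France 135 (2007), 549--564.

\bibitem[HH]{HH} D. Harbater and J. Hartmann, \emph{Patching over fields}, Israel J. Math. 176 (2010), 61--107.

\bibitem[HW]{HW} Y. Harpaz and O. Wittenberg, \emph{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. 33 (2020), 775--805.

\bibitem[KLN]{KLN} J. K\"onig, F. Legrand and D. Neftin, \emph{On the local behavior of specializations of function field extensions}, Int. Math. Res. Not. (2019), 2951--2980.

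\bibitem[KN]{KN} J. K\"onig and D. Neftin, \emph{The local dimension of a finite group over a number field}, Trans. Amer. Math. Soc. 375 (2022), 4783--4808.

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rationally connected varieties over local fields}, Ann. of Math. 150 (1999), 357--367.

\bibitem[KS]{KS} J. Koll\'ar and E. Szab\'o, \emph{Rationally connected varieties over finite fields}, Duke Math. J. 120 (2003), 251--267.

\bibitem[Lin]{Linh} Nguyen Manh Linh, \emph{Sur les espaces homog\`enes de Borovoi--Kunyavski\u{\i}}, arXiv preprint, 2022.

\bibitem[MB90]{MB90} L. Moret-Bailly, \emph{Extensions de corps globaux \`a ramification et groupe de Galois donn\'es}, C. R. Acad. Sci. Paris 311 (1990), 273--276.

\bibitem[MB03]{MB03} L. Moret-Bailly, \emph{$R$-\'equivalence simultan\'ee de torseurs : un compl\'ement \`a l'article de P. Gille}, J. Number Theory 91 (2001), 293--296; and \emph{Sur la $R$-\'equivalence de torseurs sous un groupe fini}, J. Number Theory 99 (2003), 383--404.

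\bibitem[RR]{RR} M. S. Raghunathan and A. Ramanathan, \emph{Principal bundles on the affine line}, Proc. Indian Acad. Sci. Math. Sci. 93 (1984), 137--145.

\bibitem[Sca]{Sca} F. Scavia, \emph{Noether's problem for $A_6$ and $A_7$}, arXiv:2609.15163, 2026.

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Cohomologie galoisienne}, fifth edition, Lecture Notes in Math. 5, Springer, 1994.

\end{thebibliography}
\end{document}
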